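\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\E}{{\bf E}}
\newcommand{\PP}{{\bf P}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tod}{\stackrel{d}{\rightarrow}}
\newcommand{\toP}{\stackrel{P}{\rightarrow}}
\begin{document}

\begin{center}
{\Large \bf Scaling limits for the components and the fires in the mean-field forest fire model.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Consider $n$ vertices between which edges appear at rate $1/n$. Lightning hits each vertex at rate $\lambda_n$ and destroys all the edges of its component. For $1/n\ll\lambda_n\ll1$ the graph is known to become critical at time $1$ and to remain so. We find the limit laws of the largest component and of the size of the fires at all later times, over this whole range of rates. When $\lambda_n=\lambda n^{-1/3}$, the component sizes normalized by $n^{2/3}$ converge to a stationary multiplicative coalescent with linear deletion, as predicted by Martin and R\'ath. For larger rates the fires have size of order $\lambda_n^{-2}$, and for smaller rates of order $\sqrt{n/\lambda_n}$. The same results hold for mean-field frozen percolation, where they confirm the exponents conjectured by R\'ath in 2009.
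\end{abstract}

\section{Introduction.}
\subsection{The Model.}
Our subject is the {\it forest fire model} of R\'ath and T\'oth \cite{RT}. Start with the empty graph on $\{1,\ldots,n\}$. Each absent edge appears at rate $1/n$, and each vertex is hit by lightning at rate $\lambda_n$, where
\begin{equation}\label{rate}
\lambda_n\to0,\qquad n\lambda_n\to\infty .
\end{equation}
The component of the vertex which is hit {\it burns}, that is, all its edges are deleted. Its number of vertices is the {\it size of the fire}. We treat at the same time {\it frozen percolation} \cite{R1}, which differs only in that burnt vertices stay isolated forever.

In the forest fire model the {\it age} $a_i(t)$ of vertex $i$ is the time since it last burnt, or $t$ if it has not burnt. In frozen percolation we put $a_i(t)=0$ if $i$ has burnt, and $a_i(t)=t$ otherwise.

For a probability measure $\pi\ne\delta_0$ on an interval $[0,T]$, let $\rho(\pi)$ be the largest eigenvalue of the operator with kernel $\min(a,b)$ on $L^2(\pi)$. Let $x\ge0$ be its eigenfunction with $\int x^2d\pi=1$, and put $m_k(\pi)=\int x^kd\pi$. We shall use the following law of large numbers.

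\medskip\noindent
{\bf (A)} {\it Under (\ref{rate}) the empirical distribution of the ages converges in probability, in the L\'evy metric and uniformly on bounded time intervals, to a deterministic weakly continuous family $(\pi_t)$. Moreover, $\rho(\pi_t)=1$ for $t\ge1$.}
\medskip

\noindent
For the forest fire model this is due to Crane, R\'ath and Yeo \cite{CRY}. For frozen percolation it says that the fraction of unburnt vertices tends to $\min(1,1/t)$, see \cite{R1}. Our limits depend on the model and on the time only through
\[
\varphi(t)=m_1(\pi_t)^3/m_3(\pi_t).
\]
This is the limiting rate of burning \cite{CRY}. For frozen percolation it equals $t^{-2}$.

There are three regimes:
\[
{\rm (I)}\ \ n^{1/3}\lambda_n\to\infty,\qquad
{\rm (II)}\ \ n^{1/3}\lambda_n\to\lambda\in(0,\infty),\qquad
{\rm (III)}\ \ n^{1/3}\lambda_n\to0 .
\]

Let $W$ be a standard Brownian motion. Denote by $\gamma(u)=(\gamma_1(u),\gamma_2(u),\ldots)$ the ordered lengths of the excursions of $W(s)+us-s^2/2$ above its running minimum. This is a random element of the space $l_2$ of nonnegative, nonincreasing, square summable sequences \cite{A}. By Janson and Spencer \cite{JS}, the measure $\E\sum_i\gamma_i(u)\delta_{\gamma_i(u)}$ has density
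\begin{equation}\label{nu}
\nu_u(y)=\frac{\Psi(y^{3/2})}{\sqrt{2\pi y^3}}
\exp\Big\{-\frac{y^3}6+\frac{y^2u}2-\frac{yu^2}2\Big\},\qquad y>0,
\end{equation}
where $\Psi$ is the moment generating function of the area under a standard Brownian excursion. For $\Lambda>0$ put
\begin{equation}\label{gen}
{\mathcal A}_\Lambda f(u)=f'(u)+\Lambda\int_0^\infty\big(f(u-y)-f(u)\big)\nu_u(y)\,dy .
\end{equation}
We shall show that ${\mathcal A}_\Lambda$ generates a Markov process with a unique invariant law. Let $U^\Lambda$ be its stationary version, independent of $W$, and set $\Gamma^\Lambda=\gamma(U^\Lambda(0))$.

The {\it multiplicative coalescent with linear deletion}, MCLD$(\Lambda)$, is the Markov process on $l_2$ in which blocks $y$ and $y'$ merge at rate $yy'$, and a block $y$ is deleted at rate $\Lambda y$ \cite{MR}.

Let $L(t)=(L_1(t),L_2(t),\ldots)$ be the ordered component sizes at time $t$, and let $N$ be a standard normal variable.

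\begin{theo}\label{T1}
In either model assume (\ref{rate}), let $t_n\to t>1$, and write $\varphi=\varphi(t)$.

In regime {\rm (I)},
\[
\frac{L_1(t_n)}{\lambda_n^{-2}\log(n\lambda_n^3)}\toP2\varphi .
\]

In regime {\rm (II)}, with $\Lambda=\lambda\varphi^{-1/3}$,
\begin{equation}\label{main}
\varphi^{-1/3}n^{-2/3}L(t_n)\tod\Gamma^\Lambda\quad\mbox{in }l_2 .
\end{equation}
If $\lambda_n=\lambda n^{-1/3}$, then the process $\varphi^{-1/3}n^{-2/3}L(t+s\varphi^{-2/3}n^{-1/3})$, $s\in{\mathbb R}$, converges in finite-dimensional distributions to a stationary {\rm MCLD}$(\Lambda)$.

In regime {\rm (III)},
\[
\sqrt{\lambda_n/n}\ \big(L_1(t_n),L_2(t_n)\big)\tod\big(\sqrt{2\varphi}\,N^+,0\big).
\]
\end{theo}

To describe the fires, define a scale $b_n$ and a random variable $\xi_t$ by
\[
\begin{array}{lll}
{\rm (I)}& b_n=\lambda_n^{-2},& \E F(\xi_t)=\E F(\varphi N^2),\\[3pt]
{\rm (II)}& b_n=n^{2/3},& \E F(\xi_t)=\Lambda\,\E\sum_i(\Gamma_i^\Lambda)^2F(\varphi^{1/3}\Gamma_i^\Lambda),\\[3pt]
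{\rm (III)}& b_n=\sqrt{n/\lambda_n},& \E F(\xi_t)=\E N^2F(\sqrt{2\varphi}\,|N|),
\end{array}
\]
where again $\varphi=\varphi(t)$ and $\Lambda=\lambda\varphi^{-1/3}$.

\begin{theo}\label{T2}
In either model assume (\ref{rate}). Let $1<t_1<t_2$, and let $F$ be bounded and continuous. Then in each regime
\[
\frac1n\sum_{\CC}|\CC|\,F\big(|\CC|/b_n\big)\toP\int_{t_1}^{t_2}\varphi(t)\,\E F(\xi_t)\,dt ,
\]
where the sum runs over the fires in the time interval $[t_1,t_2]$.
\end{theo}

The limit theorems for the forest fire model in \cite{RT,CFT,CRY} have the same limit for all rates (\ref{rate}), so they do not show the size of the fires. For frozen percolation with $\lambda_n=n^{-\alpha}$, R\'ath \cite{R1} conjectured that a typical burnt vertex belongs to a fire of size $n^{\min(2\alpha,(1+\alpha)/2)}$. He obtained laws of the kind appearing in (I) and (III) in iterated limits, where first $n\to\infty$ with $\lambda_n$ or $n\lambda_n$ fixed. Theorem \ref{T2} gives these exponents for every $0<\alpha<1$ and for both models.

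Martin and R\'ath \cite{MR} proposed a stationary MCLD as the limit in regime (II). R\'ath \cite{R2} proved convergence to the MCLD for frozen percolation which is started from a critical random graph and run for a time of order $n^{-1/3}$. The issue in Theorem \ref{T1} is to show that the process keeps itself in the critical window over times of order one, and reaches an equilibrium there. Recently R\'ath, Sz\H{o}ke and Yeo \cite{RSY} studied the position in the window for slightly subcritical frozen percolation, and left the limits for $\lambda_n\approx n^{-1/3}$ as conjectures. We claim no novelty for frozen percolation in regime (I).

Our method comes from Turova's work \cite{T} on critical random graphs of rank 1, which builds on Aldous \cite{A} and Martin-L\"of \cite{M}; see also \cite{BHL}. There the breadth-first walk is not Markov, but the types it meets follow a size-biased law. This gives a diffusion limit with variance $\E X\,\E X^3$ and with a drift decreasing at rate $\E X^3/\E X$. The graph of a forest fire has a kernel of unbounded rank. We show that the same argument applies when the type of a vertex is its entry in the principal eigenvector. The ratio $\E X^3/\E X$ then has a second meaning: it converts the size of a fire into the loss of criticality which the fire causes. This reduces the dynamics to a Markov process on the line.

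\subsection{The window process and the breadth-first walk.}
For $a\in[0,T]^n$ put
\[
K_{ij}=\min(a_i,a_j)/n,\qquad 1\le i,j\le n .
\]
Let $G(a)$ be the graph in which the edges $ij$ are present independently with probabilities $1-e^{-K_{ij}}$. For a vector $g$ and a set $A$ write $\la g\ra=n^{-1}\sum_ig_i$ and $g(A)=\sum_{i\in A}g_i$. Products of vectors are taken entrywise.

Let $\rho=1+\e$ be the largest eigenvalue of $K$, and let $x\ge0$ be its eigenvector with $\la x^2\ra=1$. We call $x_i$ the {\it type} of $i$, and put
\[
m_k=\la x^k\ra,\qquad S(A)=\sum_{i\in A}x_i^2 .
\]
From now on $\CC$ is the component of a uniformly chosen vertex in $G(a)$.

Let ${\mathcal F}_t$ record the times and places of the strikes, and the vertex sets burnt, up to time $t$. {\it Given ${\mathcal F}_t$, the graph at time $t$ is distributed as $G(a(t))$.} This observation comes from \cite{CRY}. To check it, condition on the times and places of all strikes. The property is clearly preserved between strikes. At a strike, the event that the burnt set is $A$ depends only on the edges meeting $A$, and all of these are then deleted. It follows that $a(t)$ is a Markov process, in which the ages of a set distributed as $\CC$ are put to zero at rate $n\lambda_n$.

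Let $\eta=\eta_n$ be $\lambda_n$, $n^{-1/3}$ and $(n\lambda_n)^{-1/2}$ in regimes (I), (II) and (III), respectively. Define the {\it window process}
\[
u_n(t)=\e(a(t))/\eta .
\]
Theorems \ref{T1} and \ref{T2} will be derived from the following result.

\begin{theo}\label{T3}
Let $t_n\to t>1$, and write $m_k=m_k(\pi_t)$.

In regime {\rm (I)}, $u_n(t_n)\toP-m_3/m_1$.

In regimes {\rm (II)} and {\rm (III)}, the process $u_n(t_n+s\eta)$, $s\in{\mathbb R}$, converges in the Skorokhod topology to a stationary process. In regime {\rm (II)} the limit is $m_3^{2/3}U^\Lambda(\varphi^{2/3}s)$. In regime {\rm (III)} it increases at speed $m_1^2$ and jumps from $u$ to $-u$ at rate $2m_1u^+/m_3$. Its marginal law is then that of $\sqrt{m_1m_3/2}\,N$.

For fixed $1<t'<t$ the variables $u_n(t')$ and $u_n(t)$ are asymptotically independent.
\end{theo}

To find the jumps of $u_n$ we explore $G(a)$. Each vertex is unrevealed, active or marked. If there is no active vertex at the beginning of step $k$, we activate an unrevealed vertex chosen with probability proportional to its type, and call it a {\it root}. Then we mark the active vertex $v_k$ which was revealed first, and activate the set ${\mathcal N}_k$ of its unrevealed neighbours.

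Let $R_k$ be the set of vertices revealed before ${\mathcal N}_k$, and let $I_k$ be the active set after step $k$. For a vector $g$ define
\begin{equation}\label{walk}
z^g(k)=\sum_{j\le k}\big(g({\mathcal N}_j)-g_{v_j}\big)
=g(I_k)-g(I_0)-g(\mbox{roots up to step }k).
\end{equation}
Given the past and $v_k$, the $k$-th increment has mean
\begin{equation}\label{inc}
(Kg-g)_{v_k}-\sum_{j\in R_k}K_{v_kj}\,g_j+O\big(n^{-1}\max|g|\big).
\end{equation}
The {\it breadth-first walk} is $z=z^x$.

\section{Proof of Theorem \ref{T3}.}
\subsection{The effect of one fire.}
Fix $T$ larger than all the times considered. Below $c$ and $C$ are positive constants which may change from line to line. They depend only on $T$, and on $\lambda$ in regime (II), unless other parameters have been fixed. We always assume that $n$ is large and $|\e|$ is small.

\begin{prop}\label{P1}
{\rm (a)} We have $x_i\le C$, $c\le m_1\le1\le m_3\le C$, and
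\[
c\,x_ix_j\le nK_{ij}\le C\min(x_i,x_j).
\]

{\rm (b)} If $\la fx\ra=0$, there is a unique $g$ with $\la gx\ra=0$ and $g-Kg=f$. It satisfies $|g_i-f_i|\le Cx_i\max|f|$.

{\rm (c)} Let $\rho_A$ be the largest eigenvalue after the ages in $A$ are put to zero, and let $s=S(A)/n$. Then
\[
\max\big\{cs,\ \rho s(1-C\sqrt s)\big\}\le\rho-\rho_A\le\rho s .
\]
\end{prop}

\noindent{\bf Proof.}
The equation $Kx=\rho x$ gives $x_i\le2a_i$, and hence $\la ax\ra\ge1/2$. Since $\min(a_i,a_j)\ge a_ia_j/T$, it also gives $x_i\ge a_i/(4T)$. Together with $\la x^2\ra=1$ this proves (a).

The matrix $K$ is positive semidefinite, being a Brownian covariance matrix. By (a), the matrix $(K_{ij}-cx_ix_j/n)$ has nonnegative entries. On the set $\{i:a_i>0\}$ it has the strictly positive eigenvector $x$, so its spectral radius is $\rho-c$. Hence the spectrum of $K$ on the orthogonal complement of $x$ lies in $[0,\rho-c]$. This gives a unique $g$, with $\la g^2\ra\le C\la f^2\ra$. Now (b) follows from $|(Kg)_i|\le a_i\la|g|\ra$.

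For (c) we use the inner product $(f,g)=\la fg\ra$. The number $\rho_A$ is the largest eigenvalue of $K-D$, where $D=K^{1/2}{\bf 1}_AK^{1/2}$ is positive semidefinite. We have $(x,Dx)=\rho s$, which gives the upper bound. Also,
\[
\|D\|\le{\rm tr}\,D=a(A)/n\le C\sqrt s,\qquad \|Dx\|^2\le\|D\|\rho s .
\]
For a unit vector $v$ with component $w$ orthogonal to $x$, and for small $s$,
\[
(v,(K-D)v)\le\rho-c\|w\|^2-(1-\|w\|^2)\rho s+2\|w\|\,\|Dx\|\le\rho-\rho s+Cs^{3/2}.
\]
This proves the lower bound when $s$ is below a small constant $c_0$. For $c_0<s\le1$, apply it to a subset of $A$ with $S/n\in[c_0/2,c_0]$, and use that $\rho_A$ decreases with $A$. \hfill$\Box$

\medskip
Introduce the scales
\[
\sigma=\max(|\e|,n^{-1/3}),\qquad
\ell=\left\{\begin{array}{ll}\sigma^{-2},&\e<0,\\ \sigma n,&\e\ge0,\end{array}\right.
\qquad \chi=\sigma\ell .
\]
Note that $\sigma^{-2}\le\ell\le\sigma n$, and that $\chi$ is nondecreasing in $\e$. We abbreviate $S=S(\CC)$, so that $S\le C|\CC|$. In the next lemma $L$ denotes the ordered component sizes of $G(a)$.

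\begin{lem}\label{L1}
{\rm (i)} For $0<\beta\le c\sigma^2$,
\begin{equation}\label{mgf}
\E e^{\beta|\CC|}-1\le C\beta\chi\,e^{C\beta n\e^+}.
\end{equation}
In particular $\E|\CC|^j\le C_j\sigma\ell^j$ for $j\ge1$. Furthermore, $\E S\ge c\chi$.

\smallskip
Consider now any sequence of age vectors with $n\to\infty$ and $\e\to0$, along which $m_1$ and $m_3$ converge. We denote their limits by the same letters.

\smallskip
{\rm (ii)} If $n\e^3\to-\infty$, then for bounded continuous $F$
\[
\sigma\E S\to m_1m_3,\qquad
\sigma\E|\CC|F(\sigma^2|\CC|)\to m_1^2\,\E F(m_1m_3N^2),
\]
and $\sigma^2L_1/\log(n\sigma^3)\toP2m_1m_3$.

\smallskip
{\rm (iii)} If $n^{1/3}\e\to u\in{\mathbb R}$, put $d=n^{2/3}$ and $\zeta=m_1m_3^{-1/3}\gamma(m_3^{-2/3}u)$. If $n\e^3\to+\infty$, put $d=\e n$ and $\zeta=(2m_1/m_3,0,0,\ldots)$. In both cases $L/d\tod\zeta$ in $l_2$, and
\begin{equation}\label{jump}
\frac nd\,\E H\Big(\frac{|\CC|}d,\frac Sd\Big)\to\E\sum_i\zeta_i\,H\Big(\zeta_i,\frac{m_3}{m_1}\zeta_i\Big)
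\end{equation}
for every continuous $H$ with $|H(y,y')|\le C(y+y')$.
\end{lem}

The proof is given in Section \ref{SL}. Convergence of component sizes inside the critical window is known for other classes of kernels, see \cite{BBBSW,HS}. We need a version for arbitrary age vectors and arbitrary $\e\to0$, because here the dynamics chooses them.

\subsection{Weak convergence.}
The functionals $\rho,m_1,m_3$ are weakly continuous at every $\pi\ne\delta_0$. Indeed, along a convergent sequence $\rho$ is bounded below, so the eigenfunctions extend to uniformly Lipschitz functions on $[0,T]$. Any limit of these is a nonnegative normalized eigenfunction, hence the principal one.

By (A) we can therefore choose $\kappa_n\to0$ with the following property. If $\tau$ is the first time $t\ge1$ at which one of
\[
|\e|,\qquad|m_1-m_1(\pi_t)|,\qquad|m_3-m_3(\pi_t)|
\]
exceeds $\kappa_n$, then $\PP\{\tau>T\}\to1$.

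For a given age vector put $u=\e/\eta$ and $J=(\rho-\rho_\CC)/\eta$. Between fires $\rho'=(x,K'x)=m_1^2$. This holds in both models, since frozen vertices have type zero. Hence for $f\in C^1$ the process
\begin{equation}\label{dyn}
f(u_n(t\wedge\tau))-\eta^{-1}\int_1^{t\wedge\tau}\LL f\,(a(t'))\,dt'
\end{equation}
is a martingale, where
\[
\LL f=m_1^2f'(u)+n\lambda_n\eta\,\E\big[f(u-J)-f(u)\big].
\]

Put $r=r(u)=\lambda_n\chi$. In all regimes $\eta\ge n^{-1/3}$, $\lambda_n\le C\eta$ and $n\lambda_n\eta^2\ge c$. Therefore
\begin{equation}\label{r}
r\le C/|u|\quad(u<0),\qquad r\ge cu^2\quad(u\ge0).
\end{equation}
In regimes (II) and (III) we also have
\begin{equation}\label{r2}
r\le n^{1/3}\lambda_n+C(u^+)^2 .
\end{equation}

\begin{prop}\label{P2}
There is $\theta\in(0,1)$ such that $V(u)=e^u+e^{-\theta u}$ satisfies
\begin{equation}\label{lyap}
\LL V\le C-cV .
\end{equation}
Consequently, for each $t_1>1$ and all large $n$,
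\begin{equation}\label{mom}
\sup_{t_1\le t\le T}\E\big[V(u_n(t));\,t<\tau\big]\le C .
\end{equation}
\end{prop}

\noindent{\bf Proof.}
By Proposition \ref{P1}(c), $cS\le n\eta J\le C|\CC|$. For small $\theta$ we may apply (\ref{mgf}) with $\beta=C\theta/(n\eta)\le C\theta\sigma^2$. This gives
\begin{equation}\label{up}
n\lambda_n\eta\,\E(e^{\theta J}-1)\le C\theta r\,e^{C\theta u^+},
\end{equation}
with $C$ independent of $\theta$.

The bounds $\E S\ge c\chi$ and $\E S^2\le C\chi\ell$ imply $\E[S;S\le C'\ell]\ge c\chi$ for a large $C'$. Since $\ell\le n\eta(1+u^+)$, we get
\begin{equation}\label{down}
n\lambda_n\eta\,\E(1-e^{-J})\ge\frac{c\,r}{1+u^+}.
\end{equation}
Thus
\[
\LL V\le e^u\Big(1-\frac{c\,r}{1+u^+}\Big)+\theta e^{-\theta u}\big(Cre^{C\theta u^+}-m_1^2\big).
\]
Choose $\theta$ so small that $C\theta\le1/2$ and $C\theta e^{\theta+C\theta u^+}\le ce^u/(2+2u^+)$ for all $u\ge-1$. Then by (\ref{r})
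\[
\LL V\le e^u\Big(1-\frac{c(u^+)^2}{1+u^+}\Big)\ \ (u\ge-1),\qquad
\LL V\le1+\theta e^{-\theta u}\Big(\frac C{|u|}-c\Big)\ \ (u<-1).
\]
This proves (\ref{lyap}). On $\{\tau>1\}$ we have $V(u_n(1))\le2e^{\kappa_n/\eta}$. By (\ref{dyn}), the expectation in (\ref{mom}) is therefore at most $C+2\exp\{(\kappa_n-c(t-1))/\eta\}$. \hfill$\Box$

\medskip
Proposition \ref{P1}(c) and the moment bounds of Lemma \ref{L1}(i) also give
\begin{equation}\label{repl}
n\lambda_n\eta\,\E\Big|J-\frac S{n\eta}\Big|\le C\sqrt\sigma\,r .
\end{equation}

\noindent
{\it Regimes (II) and (III).}
Take a sequence of age vectors along which $u$ converges and $m_k\to m_k(\pi_t)$. Let $f\in C^1$ have compact support. By (\ref{jump}) and (\ref{repl}), $\LL f\to{\mathcal B}f(u)$, where
\[
\begin{array}{ll}
{\mathcal B}f(u)=m_1^2f'(u)+\lambda\,\E\sum_i\zeta_i\big[f(u-\frac{m_3}{m_1}\zeta_i)-f(u)\big]&\mbox{in (II)},\\[6pt]
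{\mathcal B}f(u)=m_1^2f'(u)+\frac{2m_1}{m_3}\,u^+\big[f(-u)-f(u)\big]&\mbox{in (III)}.
\end{array}
\]
In (III) with limit $u\le0$ we use instead that the jump part of $\LL f$ is $O(r)$, and that $r\to0$ by (\ref{r2}). In (II) the substitution $u=m_3^{2/3}u'$ turns ${\mathcal B}$ into $\varphi^{2/3}{\mathcal A}_\Lambda$.

\begin{prop}\label{P3}
The martingale problem for ${\mathcal B}$ is well posed and has a unique invariant law. Every solution $(U(s),s\in{\mathbb R})$ with $\sup_s\E V(U(s))<\infty$ is the stationary one.
\end{prop}

\noindent{\bf Proof.}
In (III) the jump rate is locally bounded and there is no explosion, so the problem is well posed. The process regenerates at its visits to $0$. In one cycle it rises to a height $Q$ with
\[
\PP\{Q>y\}=e^{-y^2/(m_1m_3)},
\]
jumps to $-Q$, and returns to $0$. The length of a cycle has a density and a finite mean, and the time to reach $0$ is tight over bounded sets of starting points. By the renewal theorem the law at time $s$ converges, uniformly over such sets, to the law with density proportional to $\PP\{Q>|u|\}$. This proves the assertion and identifies the normal law.

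Consider (II). Every real $u$ is the limit along some sequence as above, since we may multiply all the ages by a factor tending to one. By Fatou's lemma, (\ref{lyap}) yields ${\mathcal B}V\le C-cV$. In the same way Lemma \ref{L1}(i) shows that the moments $\int y^j\nu_u(y)dy$, $j\ge1$, are locally bounded in $u$. We change variables and work with ${\mathcal A}_\Lambda$, keeping the letter $V$.

By (\ref{nu}), $\partial_u\nu_u(y)=(y^2/2-yu)\nu_u(y)$. Hence on bounded sets
\begin{equation}\label{lip}
\int y\,|\nu_u(y)-\nu_{u'}(y)|\,dy\le C|u-u'| .
\end{equation}
The martingale problem is equivalent \cite{K} to the equation
\[
U(s)=U(0)+s-\int_{s'\le s}y\,{\bf 1}\{w\le\Lambda\nu_{U(s'-)}(y)\}\,\Pi(ds',dy,dw),
\]
where $\Pi$ is a Poisson process of unit intensity on $(0,\infty)^3$. By (\ref{lip}), Picard iteration and Gronwall's inequality in $L^1$ give existence and pathwise uniqueness up to the exit from any bounded interval. The inequality for $V$ excludes explosion. We obtain a strong Markov process whose semigroup satisfies
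\[
P_hV\le e^{-ch}V+C_0(1-e^{-ch}).
\]

Choose $u_1$ with $\{V\le4C_0\}\subset[-u_1,u_1]$. For small $h$, the process started in this interval stays in $[-u_1-1,u_1+1]$ up to time $h$ with probability at least $1/2$. While it is there, its jump intensity has a density bounded below on $[-u_1-3,-u_1-2]$. So the joint law of the exit time and the exit position dominates a fixed multiple of the Lebesgue measure on $[0,h]\times[-u_1-3,-u_1-2]$. By the strong Markov property the measures $P_h(u,\cdot)$, $|u|\le u_1$, dominate one nonzero measure.

Harris' theorem \cite{HM} now gives a unique invariant law. It integrates $V$, and its total variation distance from $P_{kh}(u,\cdot)$ is at most $Ce^{-ck}(1+V(u))$. To get the last assertion apply this bound to $U(s-kh)$ and let $k\to\infty$. \hfill$\Box$

\medskip
By (\ref{lyap}), (\ref{mom}) and the maximal inequality for supermartingales, the process $u_n(t_n+s\eta)$ is stochastically bounded on bounded intervals of $s$. For $f$ as above, $|\LL f|\le C_f(1+u^2)$ by (\ref{r2}). Hence these processes are tight (\cite{EK}, Theorems 3.9.1 and 3.9.4).

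The bound (\ref{mom}) allows us to pass to the limit in (\ref{dyn}). Every limit point thus solves the martingale problem for ${\mathcal B}$ on the whole line, and has $\sup_s\E V(U(s))\le C$. By Proposition \ref{P3} it is the stationary solution.

The same argument works after conditioning on events in ${\mathcal F}_{t'}$, $t'<t$, whose probabilities are bounded away from zero. It gives the same limit, which proves the asymptotic independence.

\medskip\noindent
{\it Regime (I).}
Let $u_*=-m_3(\pi_t)/m_1(\pi_t)$, so that $-C\le u_*\le-1$. Put $G=G_1+\kappa G_2$, where
\[
G_1(u)=\big((e^{(u-u_*)/2}-1)^+\big)^2,\qquad
G_2(u)=\big((e^{\theta(u_*-u)/2}-1)^+\big)^2 .
\]

\noindent{\it Claim.} There are constants $\kappa,\delta>0$ such that, uniformly at times $t_n+O(\eta)$ before $\tau$,
\begin{equation}\label{G}
\LL G\le-cG-c\,r\,{\bf 1}\{u\ge-\delta\}+o(1).
\end{equation}

\noindent{\it Proof of the Claim.}
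For $y\ge0$ we have
\[
\begin{array}{ll}
G_2(u-y)-G_2(u)\le Ce^{-\theta u}(e^{\theta y}-1)&\mbox{for all }u,\\[3pt]
G_1(u)-G_1(u-y)\ge ce^u(1-e^{-y})&\mbox{for }u\ge-1/2 .
\end{array}
\]
By (\ref{up}) and (\ref{down}), a small $\kappa$ gives
\[
\LL G\le e^u\Big(C-\frac{c\,r}{1+u^+}\Big),\qquad u\ge-1/2 .
\]
For large $n$ we have $r(-\delta)=1/\delta$, and $r(u)=n\lambda_n^3u^2$ for $u\ge1$. Since $r$ is monotone, $r/(1+u^+)\ge1/(2\delta)$ for all $u\ge-\delta$. A small $\delta$ then gives (\ref{G}) on this half-line.

For $u\le-u_1$ with $u_1$ large, we have $G'\le-\theta G$. The jump part of $\LL G$ is at most $CG/|u|$ there, by (\ref{up}) and (\ref{r}). So (\ref{G}) holds again.

On $[-u_1,-\delta]$ we have $n\e^3\to-\infty$ and $\ell/(n\eta)\to0$. Then $n\lambda_n\eta\,\E J^2e^{\theta J}\to0$ by (\ref{mgf}) with $\beta=c/\ell$. Lemma \ref{L1}(ii) and (\ref{repl}) give
\[
\LL G=G'(u)\,m_1^2\,(1-u_*/u)+o(1)\le-cG(u)+o(1).
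\]
This proves the Claim.

\medskip
Since $G\le CV$, we can apply (\ref{G}) from time $t_n-s\eta$ and use (\ref{mom}). This gives $\E[G(u_n(t_n));t_n<\tau]\le Ce^{-cs}+o(1)$ for every $s$. So this expectation tends to zero, and $u_n(t_n)\toP u_*$. Theorem \ref{T3} is proved, given Lemma \ref{L1}. \hfill$\Box$

\medskip
For later use, apply (\ref{G}) once more on $[t_n,t_n+\eta]$. It shows that the average of $\E[r(u_n(t'));\,u_n(t')\ge-\delta,\,t'<\tau]$ over this interval tends to zero. As $t_n\to t$ was arbitrary, in regime (I)
\begin{equation}\label{rare}
\int_{t_1}^{t_2}\E\big[r(u_n(t));\,u_n(t)\ge-\delta,\ t<\tau\big]\,dt\to0 .
\end{equation}

\subsection{Proof of Lemma \ref{L1}.}\label{SL}
The size of the component of $i$ is dominated by the total progeny $Z_i$ of a branching process started from $i$, in which an individual $j$ has a Poisson$(K_{jk})$ number of children $k$. For $0<\beta\le1$ the vector $q_i=1-\E e^{-\beta Z_i}$ solves
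\begin{equation}\label{bp}
-\log(1-q)=\beta+Kq .
\end{equation}
Multiply by $x$ and average. This gives
\[
\la xq\ra^2\le\la xq^2\ra\le2\beta+2\e\la xq\ra .
\]
Since $q_i\le\beta+C\la xq\ra$, we obtain
\begin{equation}\label{tail}
\max_iq_i\le C(\sqrt\beta+\e^+),\qquad
\PP\{|\CC|\ge k\}\le C(k^{-1/2}+\e^+).
\end{equation}

\noindent{\it Proof of (\ref{mgf}).}
Explore a single component, and let $Q_k$ be the set revealed after $k$ steps. Write $v=v_{k+1}$ and
\[
X=\alpha\big(x({\mathcal N}_{k+1})-x_v\big)+\beta|{\mathcal N}_{k+1}| .
\]
If $\alpha>0$ and $\alpha^2\le\beta\le1$, then conditionally on the past, by Proposition \ref{P1}(a),
\[
\log\E e^X\le\sum_{j\notin Q_k}K_{vj}(e^{\alpha x_j+\beta}-1)-\alpha x_v
\le x_v\Big[\alpha\Big(\e-c_1\frac{S(Q_k)}n\Big)+C_1\beta\Big].
\]
Take $\alpha=C_1\beta/\sigma$, which is allowed for $\beta\le c\sigma^2$. The bound becomes
\begin{equation}\label{step}
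\alpha x_v\big(\e+\sigma-c_1S(Q_k)/n\big).
\end{equation}
Put $M=0$ if $\e=-\sigma$, and $M=1+2\sigma n/c_1$ otherwise. We claim that for a large constant $B$
\[
Y_k=\exp\big\{\alpha x(I_k)+\beta|Q_k|-B\beta\min(S(Q_k),M)\big\}
\]
is a supermartingale.

If $S(Q_k)\ge M-1$, then (\ref{step}) is nonpositive. Otherwise $S(Q_k)\le n/2$, so at least $cn$ unrevealed vertices have type at least $1/2$. With probability at least $cx_v$ one of them belongs to ${\mathcal N}_{k+1}$, and then the minimum in $Y_k$ grows by at least $1/4$. Since $e^X\ge1/2$, the conditional mean of $Y_{k+1}/Y_k$ is at most
\[
1+C\beta x_v-cx_v(1-e^{-B\beta/4}).
\]
This is at most $1$ if $B$ is large and $B\beta\le1$, which proves the claim.

Stop when the component is exhausted, and put $D=B\beta\min(S,M)$. We get $\E e^{\beta|\CC|-D}\le1+C\beta/\sigma$. By (\ref{tail}),
\[
\E\big[e^{-D}(e^{\beta|\CC|}-1)\big]\le C\beta/\sigma+\E D\le C\beta\big(\sigma^{-1}+\sqrt M+\sigma M\big)\le C\beta\chi .
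\]
Finally $D\le B\beta M\le C+C\beta n\e^+$, which proves (\ref{mgf}). The choice $\beta=c/\ell$ gives the moment bounds.

\medskip
The next statement extends the diffusion approximation of \cite{T} to our kernels. We allow the exploration to start from a partly explored graph.

\begin{prop}\label{P4}
Let $\e\to0$, and let $m_1,m_3$ converge. Start the exploration from a state with $o(\sigma n)$ revealed vertices, $|I_0|=o(\ell)$ and $x(I_0)=O(\sigma\ell)$. Fix $s_0$. Then, uniformly in $k\le s_0\ell$,
\begin{equation}\label{act}
|I_k\setminus I_0|+\#\{\mbox{roots up to step }k\}=O_P(\sqrt\sigma\,\ell),
\end{equation}
\begin{equation}\label{sb}
\sum_{j\le k}f_{v_j}=k\,\frac{\la fx\ra}{m_1}+o_P(\ell)
\end{equation}
for every uniformly bounded sequence of vectors $f$, and
\begin{equation}\label{diff}
m_1z(k)={\mathcal M}(k)+\e k-\frac{m_3}{2m_1}\,\frac{k^2}n+o_P(\sigma\ell).
\end{equation}
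Here ${\mathcal M}$ is a martingale, and $\ell^{-1/2}{\mathcal M}([s\ell])\tod\sqrt{m_1m_3}\,W(s)$ as processes.
\end{prop}

\noindent{\bf Proof.}
The variables $|{\mathcal N}_k|$ have bounded conditional moments of every order. Hence $|R_k|=O_P(\sigma n)$, and for bounded $g$ the martingale part of $z^g$ is $O_P(\sqrt\ell)=O_P(\sigma\ell)$. By (\ref{inc}), $\max_k|z(k)|=O_P(\sigma\ell)$.

A root is chosen only when the active set is empty. So by (\ref{walk}) the total type of the roots is $O_P(\sigma\ell)$, and then so is $\max_kx(I_k)$. As long as $|R_k|\le cn$, the expected number of vertices of type at most $\sqrt\sigma$ revealed in one step, the root included, is at most $C\sqrt\sigma$. These two facts give (\ref{act}).

Put $\bar f=\la fx\ra/m_1$. By Proposition \ref{P1}(b) there is a bounded $g$ with $g-Kg=f-\bar f$. By (\ref{inc}),
\[
z^g(k)=-\sum_{j\le k}(f_{v_j}-\bar f)+O_P(\sigma\ell).
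\]
On the other hand $z^g(k)=o_P(\ell)$ by (\ref{walk}) and (\ref{act}). This proves (\ref{sb}).

Apply (\ref{sb}) to $f_j=\min(b,a_j)x_j$. These vectors are Lipschitz in $b\in[0,T]$, so the error is uniform in $b$. The set $R_k$ differs from $\{v_1,\ldots,v_k\}$ by $o_P(\sigma n)$ vertices. Therefore
\[
\sum_{j\in R_k}K_{v_kj}x_j=\frac k{nm_1}(Kx^2)_{v_k}+o_P(\sigma).
\]
Insert this into (\ref{inc}) with $g=x$, and sum by parts. Use (\ref{sb}) for $f=x$ and for $f=Kx^2$, where $\bar f$ equals $1/m_1$ and $\rho m_3/m_1$, respectively. This gives the drift in (\ref{diff}).

The conditional variance of the $k$-th increment of $m_1z$ is $m_1^2(Kx^2)_{v_k}+O(|R_k|/n)$. By (\ref{sb}) these variances sum to $m_1m_3k+o_P(\ell)$. The fourth moments are bounded, so the functional central limit theorem for martingales (\cite{EK}, Theorem 7.1.4) completes the proof. \hfill$\Box$

\medskip\noindent{\it Proof of (iii).}
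Here $d$, $\ell$ and $\sigma n$ have the same order. Start with no revealed vertices. By (\ref{walk}), $z$ is at its running minimum whenever a component is completed. During one component it never falls more than $C$ below its initial value.

If $n^{1/3}\e\to u$, then by (\ref{diff})
\[
n^{-1/3}m_1z([sd])\tod\sqrt{m_1m_3}\,W(s)+us-\frac{m_3}{2m_1}s^2 .
\]
By Lemma 7 of \cite{A}, the rescaled intervals occupied by the components converge locally to the excursion intervals of this process. Their ordered lengths have the law of $\zeta$, by Brownian scaling.

If $n\e^3\to\infty$, then $m_1z([sd])/(\e d)$ converges to $s-m_3s^2/(2m_1)$. This function is positive on $(0,2m_1/m_3)$ and strictly decreasing afterwards. So one component has $(2m_1/m_3+o_P(1))d$ vertices, and all others met in the first $s_0d$ steps have $o_P(d)$ vertices.

In both cases (\ref{sb}) with $f=x^2$ shows that $S(A)=(m_3/m_1)|A|+o_P(d)$ for the components $A$ met in these steps.

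Now stop at the end of the component explored at step $[s_0d]$. For large $s_0$, Proposition \ref{P1}(c) shows that with high probability the restriction of $K$ to the remaining vertices has norm $\rho'\le1-cs_0d/n$. By counting paths, the conditional mean of the sum of squares of the remaining component sizes is at most
\[
n/(1-\rho')\le Cd^2/s_0 .
\]
The explored components with at most $\delta d$ vertices contribute at most $\delta(s_0+\delta)d^2$ to the sum of squares. Letting $\delta\to0$ and then $s_0\to\infty$, we obtain $L/d\tod\zeta$ in $l_2$, jointly with the values of $S$ on the large components.

The left side of (\ref{jump}) equals
\[
\E\sum_A\frac{|A|}d\,H\Big(\frac{|A|}d,\frac{S(A)}d\Big),
\]
where the sum runs over all components. Those with $|A|<\delta d$ contribute $O(\sqrt\delta)$ by (\ref{tail}). Those with $|A|>d/\delta$ contribute $O(\delta)$ by the bound on $\E|\CC|^2$. The remaining sum is at most $C_\delta Y/d$, where $Y$ counts the vertices in components of size at least $\delta d$. Removing one component leaves a stochastically smaller graph, so
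\[
\E Y^2\le n\E|\CC|+(\E Y)^2\le C_\delta d^2 .
\]
The remaining sum is thus uniformly integrable, and (\ref{jump}) follows.

\medskip\noindent{\it Proof of (ii).}
Now $\e=-\sigma$ and $\ell=\sigma^{-2}$, and $\omega:=n\sigma^3\to\infty$. For bounded $f$ let $g$ solve $g-Kg=f$. By Proposition \ref{P1}(b), $g=\sigma^{-1}\la fx\ra x+O(1)$.

Explore the component of a vertex $v$. At its end $z^g=-g_v$. Optional stopping and (\ref{inc}) give, after averaging over $v$,
\[
\E f(\CC)=\la g\ra+O\Big(\frac{\E|\CC|^2}{n\sigma}\Big)
=\frac{m_1\la fx\ra+O(\sigma+1/\omega)}\sigma .
\]
For $f=x^2$ this is the first assertion. For $f=1$ we have $g_v=\E Z_v$. So the component and the dominating branching process differ in mean size by $o(1/\sigma)$.

Take $\beta=y\sigma^2$ in (\ref{bp}). Then $q=O(\sigma)$ by (\ref{tail}), and so $q-Kq=O(\sigma^2)$. By Proposition \ref{P1}(b), $q=\alpha x+O(\sigma^2)$ with $\alpha=\la xq\ra\ge0$. Multiplying (\ref{bp}) by $x$ and averaging gives
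\[
\sigma\alpha+m_3\alpha^2/2=m_1y\sigma^2+O(\sigma^3).
\]
Together with the comparison of the means, this yields
\[
\sigma^{-1}\E\big(1-e^{-y\sigma^2|\CC|}\big)\to\frac{m_1}{m_3}\big(\sqrt{1+2m_1m_3y}-1\big).
\]
These functions are concave in $y$, so their derivatives converge:
\[
\sigma\E|\CC|e^{-y\sigma^2|\CC|}\to m_1^2(1+2m_1m_3y)^{-1/2}.
\]
We have already proved this for $y=0$. The second assertion follows by the continuity theorem for Laplace transforms.

We turn to $L_1$. Put $\beta_*=1/(2m_1m_3)$. The vector $f=\beta_*+x^2/(2m_3^2)-x/m_3$ satisfies $\la fx\ra=0$. Take $g$ from Proposition \ref{P1}(b), and set $w=\sigma x/m_3+\sigma^2g$. Since $g\ge-Cx$, we have $0\le w\le C\sigma$. Moreover,
\[
\log(1+w)-Kw=\beta_*\sigma^2+O(\sigma^3).
\]
Fix $0<\delta<1/2$ and let $\beta=(1-\delta)\beta_*\sigma^2$. Then $\exp(\beta+Kw)\le1+w$ for large $n$. Induction over the generations gives $\E e^{\beta Z_i}\le1+w_i$. So for $k\ge\ell$ the expected number of components of size at least $k$ is at most
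\[
\frac nk\,\frac{C\sigma}{e^{\beta k}-1}\le C\omega e^{-\beta k}.
\]
Hence $L_1\le(1+o_P(1))\,\ell\log\omega/\beta_*$.

For the lower bound, call an active set $I$ {\it good} if $|I|\le\sigma^{1/3}\ell$ and $m_1\sigma x(I)\in[1,2]$. Suppose that $o(\sigma n)$ vertices are revealed and that the active set is empty or good. By (\ref{diff}),
\[
m_1\sigma z([s\ell])\tod\sqrt{m_1m_3}\,W(s)-s ,
\]
uniformly over such states. Started anywhere in $[1,2]$, this Brownian motion stays positive up to a time $s\ge1$ and ends in $(1,2)$ with probability at least $cs^{-3/2}e^{-\beta_*s}$.

Fix a large $s$, and group the steps into blocks of length $[s\ell]$. By (\ref{act}), a block leads from a good set to a good set, without completing the component, with probability at least $e^{-(1+\delta)\beta_*s}$. It leads from the empty set to a good set with probability at least $c$.

A {\it trial} starts from the empty active set. It succeeds if the first block reaches a good set, and the next $\lceil(1-\delta)\log\omega/(\beta_*s)\rceil$ blocks all end in good sets within the same component. After a success, or at the first failure, we complete the current component. Given the past, a trial succeeds with probability at least $c\,\omega^{-1+\delta^2}$.

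By the upper bound on $L_1$, with high probability $[\omega/\log^2\omega]$ trials reveal only $O(\omega\ell/\log\omega)=o(\sigma n)$ vertices. So with high probability one of them succeeds. This gives a component with at least $(1-2\delta)\ell\log\omega/\beta_*$ vertices, and (ii) is proved.

\medskip
It remains to show that $\E S\ge c\chi$. Otherwise there is a sequence with $n\to\infty$, $\e\to0$ and $\E S/\chi\to0$. A subsequence satisfies the assumptions of (ii) or of (iii). In the first case $\E S/\chi\to m_1m_3$. In the second case $\chi$ has order $d^2/n$, and (\ref{jump}) with $H(y,y')=y'$ gives a positive limit. Both are contradictions, and Lemma \ref{L1} is proved. \hfill$\Box$

\section{Proof of Theorems \ref{T1} and \ref{T2}.}
\subsection{The components.}
Given ${\mathcal F}_{t_n}$, the graph is $G(a(t_n))$. Theorem \ref{T3} and Lemma \ref{L1} therefore give the three limits at time $t_n$. In regime (I) we substitute $\sigma=(1+o_P(1))\lambda_nm_3/m_1$ into (ii). In regime (II) we apply (iii). In regime (III) we apply (iii) when the limit of $u$ is positive. When it is not, we use
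\[
\frac{\lambda_n}n\,\E\sum_iL_i^2=\lambda_n\E|\CC|\le Cr\to0 .
\]

Now let $\lambda_n=\lambda n^{-1/3}$. From the first observation time run a second process with the same Poisson clocks, in which burnt vertices are removed. For frozen percolation remove also the vertices which are already frozen. After the scaling in Theorem \ref{T1}, the component sizes of the second process form exactly an MCLD$(\Lambda)$.

By \cite{R2}, the law of an MCLD at a fixed time depends continuously on its initial state in $l_2$. So by (\ref{main}) the second process converges in finite-dimensional distributions to the MCLD$(\Lambda)$ started from $\Gamma^\Lambda$. It is enough to show that at a given observation time the two processes are at $l_2$ distance $o_P(n^{2/3})$. Stationarity of the limit then follows from (\ref{main}).

Isolated vertices contribute at most $\sqrt n$ to this distance, which settles frozen percolation. Consider the forest fire model.

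If all fires after the first observation time are suppressed, the sum of squares of the component sizes remains $O_P(n^{4/3})$. This follows from the Feller property of the multiplicative coalescent \cite{A}. Each vertex is hit with probability $O(n^{-2/3})$. Hence the set $B$ of vertices removed up to the given time has size $O_P(n^{2/3})$.

Call an edge arrival or a strike {\it extra} if it involves a vertex which has already been removed. Given the second process, the extra events are Poisson with the original rates. Each vertex of $B$ has an extra edge with probability $O(n^{-1/3})$, and an extra edge into $B$ with probability $O_P(n^{-2/3})$. So with high probability no vertex of $B$ has
\begin{itemize}
\item both an extra strike and an extra edge, or
\item two extra edges, one of which leads into $B$.
\end{itemize}

On this event no fire reaches a vertex which the second process retains at that moment. Indeed, the first fire to do so must travel along a path through a removed vertex, and the first removed vertex on this path is of one of the two excluded kinds. So the two graphs agree outside $B$.

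There are $O_P(n^{1/3})$ extra edges. Consider the components of the second process which are adjacent to a vertex of $B$ with two or more extra edges. The conditional mean of their total size is at most
\[
C|B|\,n^{-1/3}\,n^{-4/3}\sum_A|A|^2=O_P(n^{1/3}),
\]
where $A$ runs over the components of the second process. All other components only gain pendant vertices. The distance is therefore $O_P(\sqrt n)$, and Theorem \ref{T1} is proved. \hfill$\Box$

\subsection{The fires.}
Stop at time $\tau$. The sum in Theorem \ref{T2} then has compensator $\int_{t_1}^{t_2}h_n(t)\,dt$, where
\[
h_n(t)={\bf 1}\{t<\tau\}\,\lambda_n\E\big[|\CC|F(|\CC|/b_n)\big],
\]
and the expectation refers to $G(a(t))$. By Lemma \ref{L1}(i), $|h_n|\le Cr$. The predictable quadratic variation of the compensated sum grows at rate at most $C\lambda_n\E|\CC|^2/n\le C\sigma r$.

Before $\tau$ we have $\sigma\to0$ uniformly. The integral $\int_{t_1}^{t_2}\E[r;t<\tau]\,dt$ is bounded: by (\ref{r}) and (\ref{rare}) in regime (I), and by (\ref{r2}) and (\ref{mom}) otherwise. So it suffices to find the limit of the compensator.

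In regime (I), by (\ref{rare}) we may restrict to $u_n(t)<-\delta$, where $h_n$ is bounded. Theorem \ref{T3} and Lemma \ref{L1}(ii) give $h_n(t)\toP\varphi\,\E F(\varphi N^2)$, and the result follows.

In regime (II), Theorem \ref{T3} and (\ref{jump}) show that $h_n(t)$ converges in distribution to a variable with mean
\[
\lambda\varphi^{2/3}\,\E\sum_i(\Gamma_i^\Lambda)^2F(\varphi^{1/3}\Gamma_i^\Lambda)=\varphi\,\E F(\xi_t).
\]
The stationary process $U^\Lambda$ is integrable and its increments have mean zero. So (\ref{gen}) with $f(u)=u$ gives $\Lambda\E\sum_i(\Gamma^\Lambda_i)^2=1$, and the law of $\xi_t$ is indeed a probability measure.

In regime (III), $h_n(t)\tod2\varphi(N^+)^2F(\sqrt{2\varphi}\,N^+)$ in the same way. The mean is again $\varphi\,\E F(\xi_t)$.

In the last two regimes $h_n(t)$ is bounded in $L^3$, by (\ref{r2}) and (\ref{mom}). Its values at distinct times are asymptotically independent, by Theorem \ref{T3}. By dominated convergence the mean of the compensator tends to the required integral, and its variance tends to zero. This proves Theorem \ref{T2}. \hfill$\Box$

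\begin{rem}
The theorems do not cover the moment $t=1$, at which the graph first becomes critical. We also do not have a closed formula for the invariant law of (\ref{gen}).
\end{rem}

\end{document}
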